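# Admissibility and irreducibility in the coherent cohomology of the Drinfeld tower

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a finite extension of $\mathbb Q_p$. We prove that the space of analytic functions on every covering in the Drinfeld tower for $\mathrm{GL}_d(F)$ is dual to an admissible locally analytic representation. The same holds for the sections of every homogeneous vector bundle. The components of the space of functions attached to supercuspidal representations are topologically irreducible and pairwise non-isomorphic. We also determine the non-smooth constituents of their de Rham complexes. There is no restriction on $d$, $F$, $p$ or the level.

## 1. Introduction

Let $\varpi$ be a uniformizer of $F$, let $d\ge2$, and put $G=\mathrm{GL}_d(F)$. Let $D$ be the division algebra of invariant $1/d$ over $F$, with uniformizer $\Pi$. We work over a finite extension $K$ of $\breve F$. Let $X=\mathbb P^{d-1}_K$, and let $\Omega\subset X$ be the complement of the $F$-rational hyperplanes.

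Fix $r\ge1$. Let $\mathcal M_r$ be the $r$-th Drinfeld covering, in the normalization of Rapoport–Zink, and put
$$\Sigma=\mathcal M_{r,K}/\varpi^{\mathbb Z},\qquad \Delta=D^\times/\varpi^{\mathbb Z}(1+\Pi^r\mathcal O_D).$$
The map $\pi:\Sigma\to\Omega$ is a $G$-equivariant finite étale $\Delta$-torsor.

The $\ell$-adic cohomology of $\Sigma$ realizes the local Langlands correspondence. For $r=1$, Wang [Wa] proved this locally for supercuspidal representations. The coherent cohomology of $\Sigma$ is expected to play a similar role in the $p$-adic Langlands correspondence, as it does for $\mathrm{GL}_2(\mathbb Q_p)$ [DL]. The two basic questions are whether it is admissible and whether its supercuspidal components are irreducible. We answer both.

### Results

Call an irreducible representation of $\Delta$ *cuspidal* if its Jacquet–Langlands transfer to $G$ is supercuspidal. The character identity defining the transfer shows that this notion is invariant under $\mathrm{Aut}(\mathbb C)$. It therefore defines a central idempotent of $\mathbb Q[\Delta]$, and makes sense over $K$.

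For a finite-dimensional $K$-representation $\rho$ of $\Delta$, put
$$\mathcal V_\rho=\mathrm{Hom}_\Delta(\rho,\pi_*\mathcal O_\Sigma),\qquad M_\rho=\mathcal V_\rho(\Omega)=\mathrm{Hom}_\Delta(\rho,\mathcal O(\Sigma)).$$
Let $\mathcal V$ be the cuspidal summand of $\pi_*\mathcal O_\Sigma$. Both $\mathcal V_\rho$ and $\mathcal V$ are $G$-equivariant vector bundles with flat connection.

**Theorem A.** *Let $E$ be a $\mathrm{GL}_d$-equivariant algebraic vector bundle on $X$. Then the strong dual of $H^0(\Sigma,\pi^*E)$ is an admissible locally $F$-analytic representation of $G$.*

By Serre duality this representation is $H^{d-1}_c(\Sigma,\pi^*E^\vee\otimes\omega_\Sigma)$.

**Theorem B.**

1. *Let $H\subset G$ be any open subgroup. The closed $H$-stable subspaces of $\mathcal V(\Omega)$ are exactly the spaces $\mathcal V_0(\Omega)$, where $\mathcal V_0\subset\mathcal V$ is an $H$-stable flat subbundle.*
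2. *If $\rho$ is absolutely irreducible and cuspidal, then $M_\rho$ is a topologically irreducible representation of $G$.*
3. *For all $\rho,\rho'$ we have $\mathrm{Hom}^{\rm cont}_G(M_\rho,M_{\rho'})=\mathrm{Hom}_\Delta(\rho',\rho)$.*

**Theorem C.** *Let $\rho$ be absolutely irreducible and cuspidal. Let $M^i$ be the space of $\mathcal V_\rho$-valued $i$-forms on $\Omega$, and let $B^i\subset M^i$ be the exact forms.*

1. *$H^0(\Omega,\mathcal V_\rho\otimes\mathcal O(k))$ is topologically irreducible for every $k>-d$.*
2. *$B^i$ is closed and topologically irreducible for $1\le i\le d-1$.*
3. *$H^i_{\rm dR}(\Omega,\mathcal V_\rho)=0$ for $i<d-1$.*

*Hence, for $0<i<d-1$, the space $M^i$ has length two, with constituents $B^i$ and $B^{i+1}$. The space $M^{d-1}$ is an extension of the dual of an admissible smooth representation by $B^{d-1}$.*

We do not identify that smooth representation here. Nor do we prove finite length for non-cuspidal irreducible $\rho$ of dimension greater than one. These exist only for composite $d$, and Theorem A does apply to them.

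### Previous results

- For $\Omega$ itself, admissibility is due to Schneider–Teitelbaum [ST1] and Orlik [Or].
- For $\mathrm{GL}_2(\mathbb Q_p)$, admissibility and irreducibility at all levels are due to Dospinescu–Le Bras [DL] and Colmez [Co], using the $p$-adic Langlands correspondence. Pan [Pa] gave another proof of admissibility.
- For $\mathrm{GL}_2(F)$ and the first covering, admissibility was addressed by Patel–Schmidt–Strauch [PSS]. Ardakov–Wadsley [AW] proved admissibility and settled irreducibility for torsion equivariant line bundles with connection. Qiu–Su [QS, §6.2] obtained admissibility at higher level using unitary Shimura curves.
- For general $d$, Junger [Ju] computed the supercuspidal de Rham cohomology of the first covering. Dospinescu–Nizioł [DN] proved that the smooth representations $H^i_{{\rm dR},c}(\Sigma)$ are admissible.
- Li–Su–Wu [LSW] proved a finite presentation property for the coherent cohomology. They point out that its admissibility "is not formal and is not known in general".

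To my knowledge, for $d\ge3$ neither admissibility nor irreducibility of $M_\rho$ was known for any cuspidal $\rho$, even on the first covering. Irreducibility at arbitrary level also appears to be new for $d=2$ and $F\ne\mathbb Q_p$.

### Method

An analytic vector in the dual of $H^0(\Sigma,\pi^*E)$ defines a linear form on the relative de Rham cohomology of the action map $\Sigma\times\mathrm{GL}_d\to X$. This cohomology is motivic. We can therefore apply Scholze's motivic version [S2] of the results of Fargues–Scholze [FS].

Universal local acyclicity on the stack of bundles shows that analytic vectors of a fixed radius are carried by one affinoid. A compactness argument in the style of Kiehl then gives admissibility.

For cuspidal $\rho$, cleanness shows that the relevant classes have compact support. A Lie algebra computation, modelled on Beilinson–Bernstein localization and the Artin–Rees lemma, then excludes quotients supported on the boundary of $\Omega$.

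### Notation

Analytic spaces are Berkovich spaces, and smooth spaces have no boundary [Be]. Put $\mathfrak g=\mathfrak{gl}_d(K)$. A prime on a locally convex space denotes its strong dual. We write $E(Y)=H^0(Y,\pi^*E)$.

Let $x_1,\dots,x_d$ be homogeneous coordinates on $X$. For $m\ge1$, let $Z_m\subset\Omega$ be the affinoid defined by $|x_i/l|\le|\varpi|^{-m}$ for all $i$ and all unimodular $F$-linear forms $l$. Finitely many of these inequalities suffice. The strict inequalities define a Stein open set $\Omega_m$, and $\Omega_m\subset Z_m\subset\Omega_{m+1}$. Put $\Sigma_m=\pi^{-1}\Omega_m$.

Let $\mathbb G^\circ$ be the analytic group $\{|g-1|<1\}$. For $n\geq 1$, put $\mathbb G_n=\{|g-1|\le|\varpi|^n\}$ and $G_n=1+\varpi^nM_d(\mathcal O_F)$.

## 2. Input from the stack of bundles

We use Berkovich motives $\mathcal D_{\rm mot}(-)$ with rational coefficients. They are defined compatibly for analytic spaces and for small v-stacks ([S1, §12], [S2, §2]). Let $\mathrm{Bun}$ be the stack of rank $d$ bundles on the Fargues–Fontaine curve of $F$. We use the following results.

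**(M1)** [S1] $\mathcal D_{\rm mot}$ is a six-functor formalism with excision, in which smooth maps are cohomologically smooth. The category attached to a $K$-affinoid is rigid. Hence $R\Gamma(Z,-)$ commutes with colimits for a compact analytic domain $Z$.

**(M2)** [S1, Theorem 4.1 and the cancellation theorem] Let $\mathcal F$ be a functor from strictly totally disconnected Banach rings over $S$ to $\mathcal D(\mathbb Q)$ that commutes with finite products and filtered colimits. Then $\mathcal F$ extends to an arc-hypersheaf. If this sheaf is ball-invariant, it defines an object of $\mathcal D_{\rm mot}(S)$ with $R\Gamma(Y,\mathcal F)=\mathcal F(Y)$.

**(M3)** [S2, §2 and Theorem 3.1] $\mathrm{Bun}$ is cohomologically smooth, with trivial dualizing complex. Sheaves on the stratum indexed by $b$ are smooth representations of $G_b(F)$ with coefficients in $\mathcal D_{\rm mot}(\overline{\mathbb F}_p)$. A sheaf whose restriction to every stratum is admissible is suave, that is, universally locally acyclic.

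**(M4)** [S2, §6] After adjoining $\sqrt p$, the spectral Bernstein centre acts $\mathcal D_{\rm mot}(\overline{\mathbb F}_p)$-linearly on the identity functor of $\mathcal D_{\rm mot}(\mathrm{Bun})$. The étale realization of this action is the action constructed in [FS].

A point of $X$ defines a minuscule modification of the trivial bundle. The resulting map $[X/G]\to\mathrm{Bun}\times\mathrm{Spd}\,K$ is cohomologically smooth, since after base change it is an open subspace of a projective bundle.

Replace $\mathrm{Bun}$ by the connected component containing the image. Its open basic stratum is $[*/D^\times]$. The preimage of this stratum in $X$ is $\Omega$, and the induced $D^\times$-torsor is the Drinfeld tower $\mathcal M_\infty$ ([SW1, §7], [SW2, Lectures 23–24]).

Let $\mathbb L$ be the local system $\mathbb Q[\Delta]$ on the basic stratum, and let $\mathbb L_c$ be its cuspidal summand. We use the same symbols for their pullbacks. On $\Omega$ we have $\mathbb L=\pi_*\mathbb Q$.

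**Proposition 2.1.** *Let $S$ be a smooth $K$-analytic space, and let $(q,f):T\to\mathrm{Bun}\times S$ be cohomologically smooth. Let $j:T_\Omega\to T$ be the preimage of the basic stratum.*

1. *The functor $\mathcal B\mapsto j_*(\mathbb L\otimes f^*\mathcal B)$ on $\mathcal D_{\rm mot}(S)$ commutes with colimits.*
2. *For all $\mathcal B$ we have $j_!(\mathbb L_c\otimes f^*\mathcal B)=j_*(\mathbb L_c\otimes f^*\mathcal B)$.*

*Proof.* Let $j_0$ be the inclusion of the basic stratum. By (M3), $\mathcal A=j_{0!}\mathbb L^\vee$ is suave. The formal properties of suave objects [HM, §4.4] give, on $\mathrm{Bun}\times S$,
$$\mathcal Hom(\mathrm{pr}_1^*\mathcal A,\mathrm{pr}_2^*\mathcal B)=\mathrm{pr}_1^*\mathcal Hom(\mathcal A,\mathbb Q)\otimes\mathrm{pr}_2^*\mathcal B .$$
Smooth pullback commutes with $\mathcal Hom$, so
$$j_*(\mathbb L\otimes f^*\mathcal B)=q^*j_{0*}\mathbb L\otimes f^*\mathcal B .$$
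This proves (1). For (2), it remains to show that $j_{0*}\mathbb L_c$ vanishes on the non-basic strata.

In characteristic zero, the irreducible $L$-parameters form a union of connected components of the coarse moduli space of parameters. Let $\epsilon$ be the corresponding idempotent, acting by (M4).

The sheaves on a stratum are generated, over $\mathcal D_{\rm mot}(\overline{\mathbb F}_p)$, by compact inductions of the unit from open pro-$p$ subgroups. Their endomorphism rings are the usual Hecke algebras, and these embed in their $\ell$-adic versions. So on each stratum $\epsilon$ acts by the same element of the Bernstein centre of $G_b(F)$ as in the $\ell$-adic theory.

For non-basic $b$ this element is zero, because all parameters factor through a proper Levi subgroup [FS, Theorem IX.7.2]. On $\mathbb L_c$ it is the identity, by compatibility with the Langlands correspondence for $D^\times$ [HKW, Theorem 1.0.3]. Since $j_{0*}$ is fully faithful, $\epsilon$ is also the identity on $j_{0*}\mathbb L_c$. The non-basic restrictions of this sheaf therefore vanish. ∎

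## 3. Relative de Rham cohomology as a motivic sheaf

De Rham realizations of analytic motives are studied in [LV]; see also [ABLRS] and [Ao]. We give a direct construction of the form that we need.

Let $S$ be smooth over $K$, and let $E$ be a vector bundle on $S$. For $Y\to S$ smooth, put $\mathrm{DR}_Y=\Omega^\bullet_{Y/S}\otimes E$. Let $\mathrm{DR}^0_Y$ be the complex whose sections are the sequences of sections of $\mathrm{DR}_Y$ that tend to zero locally uniformly.

Both are complexes of étale sheaves of $\mathbb Q$-vector spaces, so their étale and analytic cohomology agree. Passing to null sequences preserves exact complexes of Fréchet spaces. Hence the Čech computations below apply to both.

**Proposition 3.1.** *There are objects $\mathbf{dR}_E,\mathbf{dR}^0_E\in\mathcal D_{\rm mot}(S)$ such that, naturally in smooth $Y\to S$,*
$$R\Gamma(Y,\mathbf{dR}_E)=R\Gamma(Y,\mathrm{DR}_Y),\qquad R\Gamma(Y,\mathbf{dR}^0_E)=R\Gamma(Y,\mathrm{DR}^0_Y).$$
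*Taking the $i$-th term of a sequence is induced by a morphism $\mathbf{dR}^0_E\to\mathbf{dR}_E$.*

*Proof.* The construction is the same for both complexes and is natural for the coordinate projections. We write it for $\mathrm{DR}$.

Let $R$ be strictly totally disconnected, let $y:\mathcal M(R)\to Y$ be a map to a smooth $S$-space, and let $I$ be a set with a map to $R$. A *neighbourhood* of $(y,I)$ is a factorization
$$\mathcal M(R)\to U\to Y\times\mathbb A^{I_0}$$
of the given map, with $I_0\subset I$ finite and the second arrow étale. Form the filtered colimit over neighbourhoods
$$\mathrm{DR}(R;Y,I)=\varinjlim_U\Gamma(U,\mathrm{DR}_U).$$
This is the complex of global sections of a complex of sheaves on the profinite set $\mathcal M(R)$. Its stalk at a point with residue field $C$ is $\mathrm{DR}(C;Y,I)$.

Call $(Y,I)$ *dense* if, at each point, the values of functions on neighbourhoods are dense in $C$. This holds whenever $I$ has dense image in $R$.

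*Claim. Suppose that $(Y,I)$ is dense. Let $Y'\to Y$ be smooth, with a lift of $y$, and let $I\to I'$ be a map over $R$. Then $\mathrm{DR}(R;Y,I)\to\mathrm{DR}(R;Y',I')$ is a quasi-isomorphism.*

We may take $R=C$. Using $I\subset I\sqcup I'\supset I'$, we may assume that $I\subset I'$. Since $Y'$ is locally étale over an affine space over $Y$, it suffices to adjoin one coordinate $t$, with value $t_0\in C$.

An étale neighbourhood of $(y,I,t_0)$ has a section over a closed disc $|t-t_0|\le\varepsilon$ in the fibre $\mathbb A^1_C$. By density, some function $\tau$ on a neighbourhood $U$ of $(y,I)$ has value at distance less than $\varepsilon$ from $t_0$. The disc is then defined over the completed algebraic closure of the residue field of the marked point of $U$.

The section descends to that field, because sections of étale sheaves are invariant under extension of algebraically closed fields. By compactness of the closed disc, after refining $U$ it extends to $\{|t-\tau|<\varepsilon\}\subset U\times\mathbb A^1$.

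Thus products of neighbourhoods $U$ with open discs are cofinal. The claim follows from the Poincaré lemma for an open disc, which is proved by termwise integration.

Now define $\mathcal F(R)=\mathrm{DR}(R;S,R)$. By the claim it commutes with finite products. If $R$ is the completed filtered colimit of rings $R_i$, then $\mathcal M(R)=\varprojlim\mathcal M(R_i)$, and
$$\varinjlim\mathcal F(R_i)=\mathrm{DR}(R;S,\varinjlim R_i)\simeq\mathcal F(R)$$
by the claim again. So $\mathcal F$ is an arc-hypersheaf by (M2).

It is concentrated in degrees $\ge0$. Filtered colimits commute with totalizations of such complexes, so $\mathcal F$ commutes with filtered colimits of arbitrary Banach rings over $S$.

For smooth $Y$, the maps
$$\mathrm{DR}(R;Y,\emptyset)\longrightarrow\mathrm{DR}(R;Y,R)\xleftarrow{\ \sim\ }\mathcal F(R)$$
give a natural map $\mathrm{DR}_Y\to\mathcal F|_{Y_{\text{ét}}}$. Let $C$ be the completed algebraic closure of the residue field of a point of $Y$. The map on stalks there is $\mathrm{DR}(C;Y,\emptyset)\to\mathcal F(C)$. It is a quasi-isomorphism because $(Y,\emptyset)$ is dense. Hence $\mathcal F(Y)=R\Gamma(Y,\mathrm{DR}_Y)$.

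Finally we check ball-invariance. Both $\mathcal F(R)$ and $\mathcal F(\mathbb B_R)$ commute with finite products and filtered colimits, so we may take $R=C$. Let $U$ run over the neighbourhoods defining $\mathcal F(C)$. Then
$$\mathcal F(\mathbb B_C)=\varinjlim_{U,\ \varepsilon>1}\mathcal F(U\times\{|t|<\varepsilon\})=\varinjlim_U\mathcal F(U)=\mathcal F(C),$$
by the Poincaré lemma. Take $\mathbf{dR}_E=\mathcal F$. ∎

## 4. The cohomology of the action map

Consider the smooth map
$$a:\Sigma\times\mathbb G^\circ\to X,\qquad a(y,g)=g^{-1}\pi(y).$$
For $Y\subset\Sigma$ open and $\mathcal B\in\mathcal D_{\rm mot}(X)$, define cohomology with supports
$$\mathbf h_\nu(Y,\mathcal B)=R\Gamma_{Y\times\mathbb G_\nu}(Y\times\mathbb G^\circ,a^*\mathcal B).$$
Fix $n\ge2$, and let $\iota:\mathbf h_{n+1}\to\mathbf h_n$ be the map enlarging supports.

The group $J=G_{n+1}$ acts by $\gamma(y,g)=(\gamma y,\gamma g)$, and $a$ is $J$-invariant. For a $J$-torsor $\kappa$, the projection formula gives $\kappa_*\kappa^*\mathcal A=\mathcal A\otimes C^\infty(J,\mathbb Q)$, where the second factor is the sheaf attached to the regular representation.

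Averaging in $C^\infty(J,\mathbb Q)$ therefore defines an idempotent $e$ on $\mathbf h_n(Y,\mathcal B)$ and on $\mathbf h_{n+1}(Y,\mathcal B)$, for $J$-stable $Y$. It is natural in $Y$ and $\mathcal B$, and it commutes with $\iota$ and $\Delta$.

**Proposition 4.1.**

1. *There are an integer $m$, depending only on $n$ and $\Sigma$, and a natural transformation $\psi:\mathbf h_{n+1}(\Sigma_m,-)\to\mathbf h_n(\Sigma,-)$ such that $\iota e=\psi\circ\mathrm{res}$.*
2. *If $\alpha$ lies in the cuspidal part of $H^*\mathbf h_{n+1}(\Sigma,\mathcal B)$, then $\iota e\alpha$ vanishes on $\Sigma\setminus\pi^{-1}Z_m$ for some $m$.*
3. *For every $\alpha\in H^*\mathbf h_{n+1}(\Sigma,\mathcal B)$ and every $m$, the class $\iota\alpha|_{\Sigma_m}$ is fixed by an open subgroup of $J$. Its average over $J$ is $\iota e\alpha|_{\Sigma_m}$.*

*Proof.* Put $T=[(X\times\mathbb G^\circ)/J]$ and $f(z,g)=g^{-1}z$. The map $(z,g)\mapsto(z,g^{-1}z)$ gives a smooth map $T\to[X/J]\times_KX$. Hence Proposition 2.1 applies with $S=X$.

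Let $T_\nu=[(X\times\mathbb G_\nu)/J]$. Let $T^\circ\subset T$ be the open substack $|g-1|<|\varpi|^n$, so that $T_{n+1}\subset T^\circ\subset T_n$. Write $\mathbb Q_{T^\circ}$ for the extension by zero of the unit on $T^\circ$, and put
$$\Phi(\mathcal A)=R\Gamma(T,\mathbb Q_{T^\circ}\otimes\mathcal A)=R\Gamma(T_n,\mathbb Q_{T^\circ}\otimes\mathcal A).$$
By averaging, $\Phi$ is a retract of the corresponding functor on the compact space $X\times\mathbb G_n$. So it commutes with colimits, by (M1).

By excision, enlarging supports factors as
$$R\Gamma_{T_{n+1}}(T,\mathcal A)\to\Phi(\mathcal A)\to R\Gamma_{T_n}(T,\mathcal A).$$
The image of $e$ on $\mathbf h_\nu(\Sigma,\mathcal B)$ is $R\Gamma_{T_\nu}(T,j_*(\mathbb L\otimes f^*\mathcal B))$. Thus $\iota e$ factors through
$$\Psi(\mathcal B)=\Phi\big(j_*(\mathbb L\otimes f^*\mathcal B)\big),$$
which commutes with colimits by Proposition 2.1(1).

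(1) The functor $\mathbf h_{n+1}(Y,-)$ is corepresented by the cofibre $\mathbf M(Y)$ of the map of free motives over $X$
$$\mathbb Q[Y\times(\mathbb G^\circ\setminus\mathbb G_{n+1})]\to\mathbb Q[Y\times\mathbb G^\circ].$$
We have $\mathbf M(\Sigma)=\varinjlim\mathbf M(\Sigma_m)$. By Yoneda, the transformation $\mathbf h_{n+1}(\Sigma,-)\to\Psi$ is an element of
$$H^0\Psi(\mathbf M(\Sigma))=\varinjlim H^0\Psi(\mathbf M(\Sigma_m)).$$
It therefore factors through some $\mathbf h_{n+1}(\Sigma_m,-)$.

(2) Let $j_m$ be the inclusion of the part of $T$ lying over $\Omega_m$. By Proposition 2.1(2), the cuspidal part of $\Psi(\mathcal B)$ is
$$\varinjlim_m\Phi\big(j_{m!}(\mathbb L_c\otimes f^*\mathcal B)\big).$$
A class coming from the $m$-th term vanishes over $\Omega\setminus Z_m$.

(3) The map $\alpha\mapsto\iota\alpha|_{\Sigma_m}$ factors through
$$R\Gamma\big([(Z_m\times\mathbb G_n)/J],\ \mathbb Q_{T^\circ}\otimes\mathbb L\otimes f^*\mathcal B\otimes C^\infty(J,\mathbb Q)\big).$$
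By compactness, this is the colimit of the same complexes with $C(J/J_1,\mathbb Q)$ in place of $C^\infty(J,\mathbb Q)$, for $J_1$ open and normal. On each of them $e$ is the average over $J/J_1$. ∎

**Remark 4.2.** Parts (2) and (3) also hold for $R\Gamma(Y,\mathcal B)$, with $\mathcal B\in\mathcal D_{\rm mot}(K)$ and $\iota=\mathrm{id}$. Use the same proof with $S$ a point and with all of $T,T_n,T_{n+1},T^\circ$ replaced by $[X/J]$.

## 5. Admissibility

Put $W=E(\Sigma)'$ and $W_m=E(\pi^{-1}Z_m)'$. Then $W=\varinjlim W_m$, and the transition maps are injective and compact.

For fixed $m$ and large $s$, the group $\mathbb G_s$ acts on $Z_m$. Since $\pi$ is finite étale, this action lifts to $\pi^{-1}Z_m$ once $s$ is large enough. By continuity, the lift agrees near $1$ with the given action of $G$. Thus $W$ is a locally $F$-analytic representation of compact type.

Let $W_m^{(n)}\subset W_m$ be the Banach space of vectors whose orbit map on $G_n$ lies in $W_m\widehat\otimes\mathcal O(\mathbb G_n)$. Its norm $\|\cdot\|_{m,n}$ is the norm of the orbit map. The space of $\mathbb G_n$-analytic vectors of $W$ is $W^{(n)}=\varinjlim_mW_m^{(n)}$.

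**Lemma 5.1.** *Suppose that for each $n$ there is an $m$ with $W^{(n)}\subset W_m$. Then $W$ is admissible.*

*Proof.* By [Em, Definition 6.1.1 and Theorem 6.1.20], it suffices to find a closed $G_n$-equivariant embedding of $W^{(n)}$ in a finite sum of copies of $\mathcal O(\mathbb G_n)$.

Let $m_1\ge m$. The inclusion $W_{m_1}^{(n)}\to W_m$ is continuous by the closed graph theorem. The action of $G_n$ on $W_{m_1}^{(n)}$ is analytic, since it is a closed subrepresentation of $W_{m_1}\widehat\otimes\mathcal O(\mathbb G_n)$ under right translation. Hence $W_{m_1}^{(n)}=W_m^{(n)}$. In particular, $\|\cdot\|_{m,n}$ and $\|\cdot\|_{m+1,n}$ are equivalent norms on $W^{(n)}$.

The compact map $W_m\to W_{m+1}$ is a norm limit of maps of finite rank. So for each $\varepsilon>0$ there are continuous linear forms $l_1,\dots,l_k$ on $W_m$ such that
$$\|v\|_{W_{m+1}}\le\max\big(\varepsilon\|v\|_{W_m},\ |l_1(v)|,\dots,|l_k(v)|\big).$$
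Applying this to the Taylor coefficients of an orbit map gives
$$\|w\|_{m+1,n}\le\max\big(\varepsilon\|w\|_{m,n},\ \max_i\|g\mapsto l_i(gw)\|\big).$$
For small $\varepsilon$ and $w\ne0$, the first term on the right is smaller than the left side. So $w\mapsto(g\mapsto l_i(gw))_i$ is the required embedding. ∎

### Analytic vectors as linear forms on cohomology

The diagonal action of $\mathfrak g$ on $\Sigma\times\mathbb G^\circ$ trivializes the relative tangent bundle of $a$. Equivariance of $E$ identifies $a^*E$ with $\pi^*E\boxtimes\mathcal O$. The relative de Rham complex of $a$ with coefficients in $a^*E$ is therefore the Chevalley–Eilenberg complex $C^\bullet(\mathfrak g,\pi^*E\boxtimes\mathcal O)$ of the diagonal action.

Laurent expansion shows that $R\Gamma_{\mathbb G_\nu}(\mathbb G^\circ,\mathcal O)$ is a nuclear Fréchet space $Q_\nu$, placed in degree $d^2$. Taking residues against the invariant volume form identifies $Q_\nu$, equivariantly, with the dual of the space of overconvergent functions on $\mathbb G_\nu$. Let $\delta\in Q_\nu$ be evaluation at $1$.

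The same expansion with coefficients in $E(Y)$ gives, naturally in Stein open sets $Y\subset\Sigma$,
$$\mathbf h_\nu(Y,\mathbf{dR}_E)\simeq C^\bullet(\mathfrak g,E(Y)\widehat\otimes Q_\nu)[-d^2].\tag{5.1}$$
As $\mathfrak g$ is unimodular, the top cohomology is the space of algebraic coinvariants
$$H^{2d^2}\mathbf h_\nu(Y,\mathbf{dR}_E)=(E(Y)\widehat\otimes Q_\nu)_{\mathfrak g}.$$
For $\mathbf{dR}^0_E$, replace $E(Y)\widehat\otimes Q_\nu$ by its space of null sequences.

Let $w\in W^{(n-1)}$. It defines a continuous map
$$o_w:E(\Sigma)\to\mathcal O(\mathbb G_{n-1}),\qquad o_w(v)(g)=w(g^{-1}v),$$
which is equivariant for left translation. Put
$$\lambda_w(v\otimes\mu)=\mu(o_w(v)).$$
This is a continuous linear form on $E(\Sigma)\widehat\otimes Q_n$, invariant under $\mathfrak g$ and $J$. It extends, with the same invariance, to $E(\Sigma_{m_1})\widehat\otimes Q_n$ for some $m_1$ depending on $w$. By Proposition 4.1(3),
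$$\lambda_w\big(\iota e[v\otimes\delta]\big)=\lambda_w(v\otimes\delta)=w(v)\qquad(v\in E(\Sigma)).\tag{5.2}$$

*Proof of Theorem A.* Choose $m$ and $\psi$ as in Proposition 4.1(1). Let $w\in W^{(n-1)}$, and let $v_i\in E(\Sigma)$ be a sequence tending to zero on $\pi^{-1}Z_m$.

The sequence $(v_i|_{\Sigma_m}\otimes\delta)_i$ defines a class in $H^{2d^2}\mathbf h_{n+1}(\Sigma_m,\mathbf{dR}^0_E)$. Its image under $\psi$ is represented by a null sequence $(\beta_i)$ in $E(\Sigma)\widehat\otimes Q_n$.

By naturality of $\psi$ for the coordinate projections, $[\beta_i]=\iota e[v_i\otimes\delta]$. So (5.2) gives
$$w(v_i)=\lambda_w(\beta_i)\longrightarrow0.$$
Thus $w$ is continuous for the norm of $E(\pi^{-1}Z_m)$, which means that $w\in W_m$. The integer $m$ does not depend on $w$, so Lemma 5.1 applies. ∎

## 6. A vanishing theorem for Lie algebra cohomology

Use the affine coordinates $z_i=x_i/x_d$, for $i<d$, on $\Omega$. Identify $\mathfrak g$ with the span of the operators $x_i\partial_j$, where $\partial_j=\partial/\partial x_j$. Put
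$$\theta=-x_d\partial_d,\qquad\xi_i=-x_i\partial_d\ \ (i<d),\qquad\mathfrak n=\bigoplus_i K\xi_i,\qquad\mathfrak s=K\theta\oplus\mathfrak n .$$
Then $\mathfrak n$ is abelian and $[\theta,\xi_i]=\xi_i$. On functions of $z$, the element $\theta$ acts as $\sum_j z_j\,\partial/\partial z_j$, and $\xi_i$ acts as $z_i\theta$.

As a space of matrices, $\mathfrak s$ consists of those whose image lies in the line $z=0$. The stabilizer of this line normalizes $\mathfrak s$ and acts trivially on $\mathfrak s/\mathfrak n$.

**Lemma 6.1.** *Let $P$ be a Noetherian module over a $K$-algebra, on which $\mathfrak s$ acts by module endomorphisms. Suppose that $P=\mathfrak nP+(\theta-c)P$ for all integers $c\le0$. Then $\theta-c$ is bijective on $H_*(\mathfrak n,P)$ for all integers $c\le0$. In particular, $H_*(\mathfrak s,P)=0$.*

*Proof.* The hypothesis passes to quotients by $\mathfrak s$-stable submodules. By Noetherian induction, we may assume the conclusion for all proper such quotients.

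Let $P(1)$ denote $P$ with $\theta$ replaced by $\theta+1$. The conclusion is stable under this twist and under extensions.

Suppose first that $\mathfrak nP=0$. Each $\theta-c$ with $c\le0$ is then a surjective endomorphism of a Noetherian module, so it is bijective. On $H_i(\mathfrak n,P)=\bigwedge^i\mathfrak n\otimes P$, the element $\theta$ acts as $\theta+i$. The conclusion follows.

Otherwise choose $\xi\in\mathfrak n$ with $\xi P\ne0$. The map $\xi:P(1)\to P$ is $\mathfrak s$-linear, and the conclusion holds for $P/\xi P$. If $\ker\xi\ne0$, it also holds for $\xi P\cong(P/\ker\xi)(1)$, and hence for $P$.

If $\ker\xi=0$, we use that $\xi$ acts as zero on $\mathfrak n$-homology. This gives exact sequences
$$0\to H_i(\mathfrak n,P)\to H_i(\mathfrak n,P/\xi P)\to H_{i-1}(\mathfrak n,P)(1)\to0 .$$
For all $i$ and all $c\le0$, the map $\theta-c$ is bijective on the middle term, so it is injective on the left term. It is therefore also injective on the right term. By the snake lemma it is surjective on the left term. ∎

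Put $M=\mathcal V(\Omega)$. Let $A_s$ be the Noetherian Banach algebra obtained by completing $U(\varpi^s\mathfrak{gl}_d(\mathcal O_K))$ $p$-adically and inverting $p$. Finitely generated $A_s$-modules carry their canonical Banach topology.

**Proposition 6.2.** *Fix $m$. The following holds for all sufficiently large $s$. Let $N$ be a finitely generated $A_s$-module. Let $M\to N$ be a continuous $\mathfrak g$-linear map with dense image, whose kernel $M_0$ generates the $\mathcal O_\Omega$-module $\mathcal V$. Then, for every Stein open set $Y\subset\Omega_m$,*
$$H^*(\mathfrak g,\mathcal V(Y)\widehat\otimes N')=0 .$$

*Proof.* Put $U=Z_m$. For $y\in U$, let $\tau(y)\in\mathrm{GL}_d$ be the translation $z\mapsto z+y$.

Let $\mathfrak s^0\subset\mathcal O(U)\otimes\mathfrak g$ be the subbundle with fibres $\mathrm{Ad}(\tau(y))\mathfrak s$. Its fibre at $y$ consists of the matrices with image in the line $y$. It is thus an equivariant subbundle of the kernel of the anchor map, and hence an ideal of the action Lie algebroid $\mathcal O(U)\otimes\mathfrak g$.

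*Step 1: degree zero.* Consider $P_M=\mathcal O(U)\widehat\otimes M=\Gamma(U\times\Omega,\mathcal V)$. Put $u_i=z_i-y_i$ and $\Theta=\sum_j u_j\nabla_{\partial/\partial z_j}$. The basis $\mathrm{Ad}(\tau)\theta$, $\mathrm{Ad}(\tau)\xi_i$ of $\mathfrak s^0$ acts on $P_M$ by $\Theta$ and $u_i\Theta$. We have
$$(\Theta-c)(u_iv)-u_i\Theta v=(1-c)u_iv .$$
So for $c\le0$, the subspace $(\Theta-c)P_M+\sum u_i\Theta P_M$ contains $\sum u_iP_M$.

Since $U\times\Omega$ is quasi-Stein, $\sum u_iP_M$ is the kernel of the restriction to the diagonal $P_M\to\mathcal V(U)$. By hypothesis, $\mathcal O(U)\otimes M_0$ surjects onto $\mathcal V(U)$.

It follows that, for every $c\le0$, the images of $\mathrm{Ad}(\tau)\theta-c$ and of the $\mathrm{Ad}(\tau)\xi_i$ span a dense subspace of $\mathcal O(U)\widehat\otimes N$.

*Step 2: all degrees.* Let $\mathcal P$ be the stabilizer of $z=0$ in $\mathbb G_1$. Then $\mathcal U=\tau(U)\mathcal P\cong U\times\mathcal P$ is an affinoid domain in $\mathrm{GL}_d^{\rm an}$.

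The Lie algebra $\mathfrak g$ acts on $\mathcal O(\mathcal U)$ by infinitesimal left translation. Take $s$ so large that $\varpi^s\mathfrak{gl}_d(\mathcal O_K)$ preserves $\mathcal O(\mathcal U)^\circ$. The completed smash product
$$\Lambda=\mathcal O(\mathcal U)\widehat\otimes A_s$$
is a Noetherian Banach algebra. Indeed, the reduction of its unit ball has a filtration whose graded ring is commutative and of finite type over the residue field.

The space $P=\mathcal O(\mathcal U)\widehat\otimes N$, with the diagonal action of $\mathfrak g$, is a finitely generated $\Lambda$-module. All its submodules are therefore closed.

View $P$ as a space of $N$-valued functions on $\mathcal U$. For $\xi\in\mathfrak s$, put
$$(\xi^\natural\varphi)(g)=(\mathrm{Ad}(g)\xi)\,\varphi(g).$$
These operators commute with $\mathcal O(\mathcal U)$. They also commute with the diagonal action of $\eta\in\mathfrak g$, because the derivative of $\mathrm{Ad}(g)\xi$ along $\eta$ is $[\eta,\mathrm{Ad}(g)\xi]$. Thus $\mathfrak s$ acts on $P$ by $\Lambda$-endomorphisms.

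Since $\mathcal P$ normalizes $\mathfrak s$, the complex $C_\bullet(\mathfrak s,P)$ is the completed base change, along $\mathcal U\to U$, of
$$\mathcal K=C_\bullet(\mathfrak s^0,\mathcal O(U)\widehat\otimes N).$$
The same holds after twisting by a character of $\mathfrak s/\mathfrak n$. By Step 1, the submodule $\mathfrak nP+(\theta-c)P$ is dense for $c\le0$. It is closed, so it equals $P$.

By Lemma 6.1, $C_\bullet(\mathfrak s,P)$ is exact. As $K$ is discretely valued, its terms are potentially orthonormalizable Banach $\mathcal O(\mathcal U)$-modules. A bounded exact complex of such modules is continuously contractible. Pulling back along $\tau:U\to\mathcal U$ shows that $\mathcal K$ is continuously contractible over $\mathcal O(U)$.

*Step 3: conclusion.* The Fréchet space $\mathcal V(Y)$ is nuclear, so
$$\mathcal V(Y)\widehat\otimes N'=\mathrm{Hom}^{\rm cont}_K(N,\mathcal V(Y))=\mathrm{Hom}^{\rm cont}_{\mathcal O(U)}(\mathcal O(U)\widehat\otimes N,\mathcal V(Y)).$$
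The ideal $\mathfrak s^0$ acts as zero on $\mathcal V(Y)$, because $\mathfrak g$ acts through the connection. The $\mathfrak s^0$-cochain complex of the displayed module is therefore $\mathrm{Hom}^{\rm cont}_{\mathcal O(U)}(\mathcal K,\mathcal V(Y))$, which is acyclic.

The cohomology of $\mathfrak g$ equals that of the algebroid $\mathcal O(U)\otimes\mathfrak g$. It vanishes by the Hochschild–Serre spectral sequence for the ideal $\mathfrak s^0$. ∎

## 7. Irreducibility

**Proposition 7.1.** *Let $M_0\subset M=\mathcal V(\Omega)$ be closed and stable under an open subgroup $H\subset G$. If $M_0$ generates $\mathcal V$, then $M_0=M$.*

*Proof.* By Hahn–Banach, it suffices to show that every $w\in M'$ vanishing on $M_0$ is zero. Extend $w$ by zero on the non-cuspidal part of $\mathcal O(\Sigma)$, and use §5 with $E=\mathcal O$.

Choose $n$ such that $w\in W^{(n-1)}$ and $G_{n-1}\subset H$. Then $o_w$ vanishes on $M_0$.

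Fix $v\in M$. By Proposition 4.1(2), the class $\iota e[v\otimes\delta]$ vanishes over $\Omega\setminus Z_m$ for some $m$.

Cover $\Omega\setminus Z_m$ by finitely many Stein open sets $Y_i$, each of the form $\{|x_j/l|>|\varpi|^{-m}\}$. For $Y=\Omega$ or $\Omega_{m+1}$, put
$$\check C(Y)=\Big[\mathcal V(Y)\to\bigoplus_i\mathcal V(Y\cap Y_i)\to\bigoplus_{i<j}\mathcal V(Y\cap Y_i\cap Y_j)\to\cdots\Big].$$
This complex computes $R\Gamma_{Z_m}(Y,\mathcal V)$. By (5.1), the class $\iota e[v\otimes\delta]$ lies in the image of
$$H^{d^2}(\mathfrak g,\check C(\Omega)\widehat\otimes Q_n)\to H^{d^2}(\mathfrak g,M\widehat\otimes Q_n).\tag{7.1}$$
We show that $\lambda_w$ vanishes on this image.

Choose $s\ge n$ so that Proposition 6.2 holds for $\Omega_{m+1}$. For large $t$, the map $g\mapsto\exp(\log g)$ is an analytic homomorphism $G_t\to A_s^\times$. It extends to a continuous homomorphism from the distribution algebra $D(G_t,K)$ to $A_s$.

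By Theorem A and [ST2, §3], the module $M/M_0$ is coadmissible over $D(G_t,K)$. The homomorphism to $A_s$ factors through one of the Banach algebras in the Fréchet–Stein presentation of $D(G_t,K)$. Hence
$$N=A_s\otimes_{D(G_t,K)}M/M_0$$
is finitely generated over $A_s$.

The map $M\to N$ is continuous, and its kernel contains $M_0$. Its image is dense because $U(\mathfrak g)$ is dense in $A_s$. So Proposition 6.2 applies to every term of $\check C(\Omega_{m+1})$.

By excision, $\check C(\Omega)\to\check C(\Omega_{m+1})$ is a quasi-isomorphism of complexes of Fréchet spaces. It remains one after completed tensor product with the Banach space $N'$. Therefore
$$H^*(\mathfrak g,\check C(\Omega)\widehat\otimes N')=0.\tag{7.2}$$

The algebra $D(G_t,K)$ acts on $\mathcal O(\mathbb G_{n-1})$ through $A_s$. So $o_w$ factors through a continuous map $N\to\mathcal O(\mathbb G_{n-1})$. Transposing gives a continuous $\mathfrak g$-linear map $Q_n\to N'$, and $\lambda_w$ is the composite
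$$M\widehat\otimes Q_n\to M\widehat\otimes N'\to K .$$
The composite of (7.1) with $\lambda_w$ thus factors through (7.2), and is zero. By (5.2), $w(v)=0$. ∎

*Proof of Theorem B.* (1) Let $M_0\subset M$ be closed and $H$-stable, and let $\mathcal V_0\subset\mathcal V$ be the coherent subsheaf that it generates. This subsheaf is stable under $H$ and $\mathfrak g$. Since $\mathfrak g$ spans the tangent bundle, $\mathcal V_0$ is a flat subbundle.

The connection on $\pi^*\mathcal V$ is trivial. Hence $\pi^*\mathcal V_0$ is spanned by horizontal sections and is the image of a horizontal projector. Averaging over $\Delta$ gives a flat decomposition $\mathcal V=\mathcal V_0\oplus\mathcal V_1$.

On $\Sigma$, the averaged projector is a matrix of functions that are constant on each geometric component. There are finitely many components, so an open subgroup of $G$ fixes it. Proposition 7.1, applied to $M_0\oplus\mathcal V_1(\Omega)$, gives $M_0=\mathcal V_0(\Omega)$. The converse is clear.

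(2) By (1), it suffices to show that $\mathcal V_\rho$ has no nonzero proper $G$-stable flat subbundle. This is known [Ta], and we recall the reason.

By duality with the Lubin–Tate tower, $\mathcal M_\infty/G$ is a projective space. So $G$ acts transitively on the geometric components of $\Sigma$. A flat subbundle of $\pi^*\mathcal V_\rho=\rho^\vee\otimes\mathcal O_\Sigma$ is given by one subspace of $\rho^\vee\otimes\overline K$ on each geometric component. Stability under $G$ makes these subspaces equal. Descent to $\Omega$ makes the common subspace $\Delta$-stable, so it is zero or everything.

(3) The same argument shows that the $G$-equivariant horizontal maps $\mathcal V_\rho\to\mathcal V_{\rho'}$ are given by $\mathrm{Hom}_\Delta(\rho',\rho)$.

Let $\varphi:M_\rho\to M_{\rho'}$ be continuous and $G$-equivariant. It is then $\mathfrak g$-linear. View sections as homogeneous of degree zero on the cone over $\Omega$. For nonzero $F$-linear forms $l,l_1$ and $v\in M_\rho$, put $v_j=x_jv/((d-1)l)$. Euler's identity gives
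$$v=\sum_jl\,\partial_jv_j,\qquad (l_1/l)\,v=\sum_jl_1\partial_jv_j .$$
As $l\partial_j$ and $l_1\partial_j$ lie in $\mathfrak g$, it follows that $\varphi$ commutes with multiplication by $l_1/l$.

These functions generate a dense subalgebra of $\mathcal O(\Omega)$. So $\varphi$ comes from a map of vector bundles. This map is horizontal because it commutes with $\mathfrak g$. ∎

## 8. Twists and the de Rham complex

*Proof of Theorem C.* (1) Put $M(k)=H^0(\Omega,\mathcal V_\rho\otimes\mathcal O(k))$, viewed as the sections of degree $k$ on the cone. There are continuous operators $x_i:M(k)\to M(k+1)$ and $\partial_i:M(k+1)\to M(k)$. They satisfy
$$\sum_i\partial_ix_i=k+d\ \text{ on }M(k),\qquad\sum_ix_i\partial_i=k+1\ \text{ on }M(k+1).$$

Suppose that $M(k+1)$ is irreducible and $k>-d$. Let $N\subset M(k)$ be nonzero, closed and $G$-stable. Then $\sum x_iN$ is dense in $M(k+1)$. Since $\partial_jx_i$ preserves $N$, we get $\partial_jM(k+1)\subset N$. The first identity gives $N=M(k)$.

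Suppose that $M(k)$ is irreducible and $k\ge0$. Let $N\subset M(k+1)$ be nonzero, closed and $G$-stable. By the second identity $\sum\partial_jN$ is nonzero, so it is dense in $M(k)$. Hence $x_iM(k)\subset N$, and the second identity gives $N=M(k+1)$.

Starting from $k=0$, which is Theorem B(2), this proves (1).

(2) By Theorem A, the differential $\nabla:M^{i-1}\to M^i$ is a continuous map of coadmissible modules. Its image $B^i$ is therefore closed [ST2, §3]. It is nonzero for $1\le i\le d-1$.

Let $\bigwedge^\bullet$ be the exterior algebra on $dx_1,\dots,dx_d$. Put $C^i=\bigwedge^i\otimes M(-i)$, the space of $i$-forms of weight zero on the cone. Let $\kappa$ be contraction with the Euler field. Then $M^i=\ker(\kappa|C^i)$. Wedging with $dx_d/x_d$ shows that $M^{i-1}=\kappa C^i$. So $B^i=\nabla\kappa C^i$.

Let $\phi$ be a degree-preserving endomorphism of $\bigwedge^\bullet$. In the Weyl–Clifford algebra generated by the $x_j$, the $\partial_j$ and $\mathrm{End}(\bigwedge^\bullet)$, form the iterated supercommutator
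$$L_\phi=[\nabla,[\kappa,\phi]].$$
It commutes with the degree in the $x_j$ and with the degree in the $dx_j$. It also commutes with $\nabla$ and $\kappa$, since $\nabla^2=\kappa^2=0$ and $[\nabla,\kappa]$ is the total weight. These four operators span $\mathfrak{gl}(1|1)$.

By the first fundamental theorem for $\mathfrak{gl}(1|1)$ [Se], the symbol of an invariant operator is a polynomial in the quadratic contractions. Those contractions are the symbols of the Lie derivatives along the vector fields $x_j\partial_k$. By induction on the order, $L_\phi$ lies in the image of $U(\mathfrak g)$.

Now let $N\subset B^i$ be nonzero, closed and $G$-stable. For $\omega\in N$ we have $\nabla\omega=\kappa\omega=0$, so
$$\nabla\kappa\phi\,\omega=L_\phi\,\omega\in N .$$
Let $N_0\subset M(-i)$ be the span of the coefficients of the elements of $N$. Varying $\phi$ gives $\nabla\kappa(\bigwedge^i\otimes N_0)\subset N$. The space $N_0$ is nonzero and $G$-stable, so it is dense in $M(-i)$ by (1). Hence $N=B^i$.

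(3) Let $\alpha$ be a cuspidal class in $H^i_{\rm dR}(\Sigma)$, with $i<d-1$. Apply Remark 4.2 to the de Rham object over a point.

For every $J=G_{n+1}$, the class $e\alpha$ vanishes outside a compact set. So it comes from $H^i_{{\rm dR},c}(\Sigma)$. This group is zero, because the compactly supported cohomology of a vector bundle on a smooth Stein space is concentrated in the top degree [vdP].

Fix $m$. By Proposition 4.1(3), we can take $J$ so small that it fixes $\alpha|_{\Sigma_m}$. Then $\alpha|_{\Sigma_m}=e\alpha|_{\Sigma_m}=0$.

Thus a form representing $\alpha$ is exact on every $\Sigma_m$. Global forms are dense in the forms on each $\pi^{-1}Z_m$, so it is a limit of globally exact forms. Exact forms are closed, so $\alpha=0$.

Finally, $M^{d-1}/B^{d-1}$ is coadmissible, and $\mathfrak g$ kills it by Cartan's formula. It is therefore dual to an admissible smooth representation [ST2, §6]. ∎
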